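\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Id}{\operatorname{Id}}

\title{Lyapunov Spectrum Rigidity of Nilmanifold Automorphisms\\ Beyond Simple Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study when an Anosov automorphism $L$ of a nilmanifold is determined, up to $C^{1+}$ conjugacy, by its Lyapunov exponents. Any number of eigenvalues may share a modulus. If the Lyapunov subspaces of $L$ are abelian, we show that $L$ is locally Lyapunov spectrum rigid exactly when it is irreducible and has sorted spectrum. In particular, a hyperbolic toral automorphism is locally Lyapunov spectrum rigid exactly when it is irreducible. For the exponents at periodic points we prove the same criterion globally and for every $L$. We also find the critical exponent for the regularity of the conjugacy, which is finite unless the nilmanifold is a torus.
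\end{abstract}

\section{Introduction}

A diffeomorphism that is $C^1$ close to an Anosov automorphism is conjugate to it by a H\"older homeomorphism. This conjugacy is seldom differentiable, since a differentiable conjugacy would preserve Lyapunov exponents. This paper concerns the converse: for which automorphisms does equality of exponents force the conjugacy to be differentiable?

Let $M=N/\Gamma$, where $N$ is a simply connected nilpotent Lie group and $\Gamma$ is a lattice. An \emph{Anosov automorphism} $L$ of $M$ is induced by an automorphism of $N$ that preserves $\Gamma$ and has no eigenvalue of modulus one on the Lie algebra $\mf n$. We use the letter $L$ for all three maps. A \emph{Lyapunov subspace} of $L$ is the sum of the generalized eigenspaces in $\mf n$ belonging to one modulus. We write $\mf n=\mf n_1\supset\mf n_2\supset\cdots$ for the lower central series, and call a nonzero quotient $\mf n_k/\mf n_{k+1}$ the $k$th \emph{layer}. The lattice gives $\mf n$ and its layers rational structures. A map is $C^{1+}$ if it is $C^{1+\theta}$ for some $\theta>0$.

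\begin{defn}
We call $L$ \emph{locally Lyapunov spectrum rigid} if for each $\theta\in(0,1)$ it has a $C^1$ neighborhood with the following property: every volume-preserving $C^{1+\theta}$ diffeomorphism in the neighborhood whose volume Lyapunov exponents, counted with multiplicity, are those of $L$ is $C^{1+}$ conjugate to $L$.
\end{defn}

Two algebraic conditions, due to DeWitt \cite{DeW}, govern this property.

\begin{defn}
We call $L$ \emph{irreducible} if its characteristic polynomial on each layer is irreducible over $\Q$. Put
\[
r(L)=\min\frac{\log|\lambda|}{\log|\mu|},
\]
where $\lambda$ and $\mu$ range over eigenvalues on the same side of the unit circle such that $\lambda$ occurs in a deeper layer than $\mu$. For a torus, put $r(L)=\infty$. We say that $L$ has \emph{sorted spectrum} if $r(L)>1$.
\end{defn}

(The first arXiv version of \cite{DeW} phrases irreducibility through the quotients $\mf n_k/[\mf n_k,\mf n_k]$. For two-step groups this is the same condition. We always use the layers.)

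Saghin and Yang \cite{SY} proved local Lyapunov spectrum rigidity, for $C^2$ perturbations, of irreducible toral automorphisms with \emph{simple spectrum}, meaning that no two eigenvalues have the same modulus. Gogolev, Kalinin, and Sadovskaya \cite{GKS20} extended this to irreducible toral automorphisms with no three eigenvalues of the same modulus and no pair of eigenvalues $\pm\lambda$ or $\pm i\lambda$ with $\lambda$ real. On nilmanifolds, DeWitt \cite{DeW} showed that for simple spectrum, rigidity is equivalent to the two conditions above. Our main result places no bound on multiplicities.

\begin{thm}\label{thm:main}
Let $L$ be an Anosov automorphism of a nilmanifold whose Lyapunov subspaces are abelian. Then $L$ is locally Lyapunov spectrum rigid if and only if it is irreducible and has sorted spectrum.

In particular, a hyperbolic toral automorphism is locally Lyapunov spectrum rigid if and only if its characteristic polynomial is irreducible over $\Q$.
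\end{thm}

The hypothesis holds on every torus, for simple spectrum, and whenever no Lyapunov exponent of $L$ is twice another. For simple spectrum our neighborhood does not depend on $\theta$, as in \cite{DeW}. The proof gives more than is stated: $f$ need not preserve a volume if its measure of maximal entropy has the exponents of $L$ (Theorem \ref{thm:sufficiency}).

We next consider periodic points. We say that $f$ has the \emph{periodic exponents} of $L$ if, whenever $f^n(y)=y$, the eigenvalues of $D_yf^n$ have the same moduli as those of $L^n$, with multiplicity. This is weaker than having the same \emph{periodic data}, which asks that the two linear maps be conjugate. Periodic data rigidity on tori has a long history; see \cite{dlL,Gog,GKS11,DG}. Recently Kalinin and Sadovskaya \cite{KS26} proved it globally for a class of automorphisms that includes some reducible ones, and Wang \cite{Wan} proved it globally for all irreducible toral automorphisms and $C^2$ diffeomorphisms. Wang points to Lyapunov rigidity and to nilmanifolds as the next problems, and notes that without simple spectrum the intermediate foliations used on the torus may be unavailable. The following theorem assumes nothing about $L$.

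\begin{thm}\label{thm:periodic}
For an Anosov automorphism $L$ of a nilmanifold $M$, the following are equivalent.
\begin{enumerate}
\item $L$ is irreducible and has sorted spectrum.
\item Every $C^{1+}$ Anosov diffeomorphism of $M$ that is topologically conjugate to $L$ and has the periodic exponents of $L$ is $C^{1+}$ conjugate to $L$.
\item Every sufficiently $C^\infty$-small volume-preserving perturbation of $L$ with the periodic exponents of $L$ is $C^1$ conjugate to $L$.
\end{enumerate}
\end{thm}

For irreducible toral automorphisms, Kalinin, Sadovskaya, and Wang \cite{KSW} showed that a $C^{1+}$ conjugacy to a $C^\infty$ diffeomorphism is $C^\infty$. On other nilmanifolds the regularity stops at $r(L)$.

\begin{thm}\label{thm:regularity}
Let $L$ be irreducible with sorted spectrum. A $C^1$ conjugacy between $L$ and a $C^\infty$ diffeomorphism is $C^r$ for every $r<r(L)$. If $M$ is not a torus, there are volume-preserving diffeomorphisms arbitrarily $C^\infty$ close to $L$, with the periodic exponents and volume exponents of $L$, for which the conjugacy is not $C^r$ for any $r>r(L)$.
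\end{thm}

One case of the classification remains open. We do not know whether the hypothesis on the Lyapunov subspaces can be removed from the sufficiency half of Theorem \ref{thm:main}. It is used only in Proposition \ref{prop:mme}, and the necessity half holds without it.

\subsection{Sketch of proof of Theorem \ref{thm:main}}

Let $g\circ L=f\circ g$. As in \cite{GKS11,DeW}, we treat the unstable exponents one at a time, beginning with the weakest. However, we construct no intermediate foliations for $f$. Instead we rescale the increments of $g$ by the derivative cocycle and project them to the bundle $E$ of the current exponent. The limit is a cocycle $G$, with values in $E$, over the action of a strong unstable subgroup (Section \ref{sec:linearizing}). It may be viewed as a non-stationary linearization of $f$ composed with $g$. Everything follows once $G$ is shown to be linear.

We first find some directions in which $G$ is invariant under holonomy (Section \ref{sec:parallel}). The amenable reduction of Kalinin and Sadovskaya \cite{KS13} gives a conformal subbundle of $E$. Minimality of the stable foliation shows that $G$ matches this subbundle with a fixed linear subspace. A volume count, which replaces the entropy argument of \cite{SY}, shows that the conformal factor is cohomologous to a constant, and the Mautner phenomenon then gives the invariance.

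Irreducibility spreads this information to all directions (Section \ref{sec:proof}). The translates of $G$ turn out to span a finite-dimensional space, so $G$ is a polynomial, and scaling leaves only the linear term.

The general plan of passing from a conformal subbundle to the whole of $E$ appears in \cite{Wan}, where it is carried out for periodic data by Fourier analysis on the torus. The idea of taking limits of translations that preserve a finite-dimensional structure comes from \cite{FKS,KS25}. The counterexamples in Section \ref{sec:necessity} are shears of the kind used in \cite{dlL,Gog,DeW}.

\section{Preliminaries}

\subsection{Automorphisms of nilmanifolds}

The group $N$ acts on $M$ on the left, preserving the Haar probability measure $m$, and $L(ax)=L(a)L(x)$. We use this action to identify $TM$ with $M\times\mf n$. Let $\mf n^u,\mf n^s$ be the unstable and stable subalgebras. The subgroups $N^u$ and $N^s$ act freely and minimally, and their orbits are the unstable and stable manifolds of $L$. We put $N_k=\exp\mf n_k$. Two conjugacies between $L$ and a given diffeomorphism differ by an affine map \cite{Wal}, so they have the same regularity.

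Let $0<\chi_1<\dots<\chi_\ell$ be the distinct positive exponents of $L$, with Lyapunov subspaces $\mf e_1,\dots,\mf e_\ell$. Put
\[
\mf s_i=\mf e_i\oplus\dots\oplus\mf e_\ell,\qquad S_i=\exp\mf s_i,\qquad \mf s_{\ell+1}=0.
\]
Exponents add under brackets, so $[\mf n^u,\mf s_i]\subset\mf s_{i+1}$. We write $w_i$ for the $\mf e_i$-component of $w\in\mf n^u$.

\emph{Until Section \ref{sec:necessity}, $L$ is irreducible and has sorted spectrum.} Then each modulus occurs in exactly one layer, and the eigenvalues on a layer are distinct. So $L$ is diagonalizable over $\mathbb C$. We fix an inner product on $\mf n$ for which the Lyapunov subspaces are orthogonal and $L$ is a similarity on each of them. If $\chi_i$ occurs in the $k$th layer, then $\mf e_i\cap\mf n_{k+1}=0$, and sortedness gives $\mf s_i\subset\mf n_k$.

As observed in \cite{DeW}, $N^s$ and $N^u$ commute. Indeed, suppose that complex eigenvectors with eigenvalues $|\lambda|<1<|\mu|$ had a nonzero bracket. Then $\lambda\mu$ would occur in a deeper layer than both $\lambda$ and $\mu$. Since $|\lambda|<|\lambda\mu|<|\mu|$, this contradicts sortedness.

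\subsection{Linear cocycles}

Let $E$ be a $\beta$-H\"older subbundle of $M\times\mf n$ and let $A(x)\colon E(x)\to E(Lx)$ be a $\beta$-H\"older cocycle, with iterates $A^n(x)$. It is \emph{fiber bunched} if $\|A(x)\|\,\|A(x)^{-1}\|<e^{\beta\chi_*}$ for all $x$ in some $\beta$-H\"older norm, where $\chi_*$ is the least absolute value of an exponent of $L$. In this case \cite[Prop.~4.2]{KS13} there are \emph{unstable holonomies}
\[
H_{x,y}=\lim_{n\to\infty}A^n(L^{-n}y)\,I_n\,A^n(L^{-n}x)^{-1}\colon E(x)\to E(y),\qquad y\in N^ux .
\]
Here $I_n\colon E(L^{-n}x)\to E(L^{-n}y)$ is any linear map within $O(d(L^{-n}x,L^{-n}y)^\beta)$ of the inclusion. The map $(x,a)\mapsto H_{x,ax}$ is continuous, and
\[
H_{y,z}H_{x,y}=H_{x,z},\qquad H_{Lx,Ly}A(x)=A(y)H_{x,y},\qquad \|H_{x,ax}-\Id\|=O(d(e,a)^\beta)\ \text{ as }a\to e.
\]
Stable holonomies $H^s_{x,y}$ are defined symmetrically. Both kinds preserve every $\beta$-H\"older invariant subbundle, because $I_n$ can be chosen to preserve it.

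\begin{thm}[{\cite[Thm.~3.4, Cor.~3.8, Thm.~3.9]{KS13}}]\label{thm:KS}
Let $A$ be fiber bunched.
\begin{enumerate}
\item Suppose that the exponents of $A$ with respect to $m$ are all equal. After passing to a finite cover and an iterate, $A$ has a nonzero $\beta$-H\"older invariant subbundle with a continuous invariant conformal structure.
\item Suppose that all exponents of $A$ at all periodic points equal $\chi$. Then there are a $\beta$-H\"older invariant flag $0=F_0\subsetneq\dots\subsetneq F_q=E$ and continuous inner products on the quotients $F_j/F_{j-1}$ for which $e^{-\chi}A$ acts isometrically.
\end{enumerate}
\end{thm}

In the second part we have used the Liv\v sic theorem to make the scalar factor in \cite{KS13} constant.

\begin{thm}[{\cite[Thms.~1.3, 3.10]{DG}, \cite[Thm.~1.3]{Kal11}}]\label{thm:DG}
Suppose that a H\"older linear cocycle over $L$ has the same list of exponents at every periodic point. Then the bundle splits into H\"older invariant subbundles, one for each distinct exponent $\chi$, of rank equal to its multiplicity. For every $\epsilon>0$, this subbundle has a H\"older norm in which the cocycle multiplies the length of each vector by a factor in $[e^{\chi-\epsilon},e^{\chi+\epsilon}]$.
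\end{thm}

\section{Irreducibility and translates}

Irreducibility will be used through the following lemma.

\begin{lem}\label{lem:density}
Suppose that $\chi_i$ occurs in the $k$th layer, and let $V\subset\mf e_i$ be a nonzero $L$-invariant subspace. For a dense set of $x\in M$, the closure of $\exp(V)x$ contains $N_kx$.
\end{lem}

\begin{proof}
The smallest rational ideal $\mf a$ containing $V$ is $L$-invariant and lies in $\mf n_k$. Its image in the $k$th layer is nonzero, so $\mf a+\mf n_{k+1}=\mf n_k$ by irreducibility. Bracketing with $\mf n$ repeatedly gives $\mf n_j\subset\mf a+\mf n_{j+1}$ for all $j\ge k$. Hence $\mf a=\mf n_k$.

Let $\eta$ be a nonzero rational linear form on $\mf n_k$. The set of $w\in\mf n_k$ with $\eta(\Ad_bw)=0$ for all $b\in N$ is a rational ideal properly contained in $\mf n_k$, so it does not contain $V$. Thus $(b,v)\mapsto\eta(\Ad_{b^{-1}}v)$ is a nonzero polynomial on $N\times V$. There are countably many $\eta$, so for almost every $(b,v)$ none of them vanishes on $w=\Ad_{b^{-1}}v$. By Green's criterion \cite{AGH}, the orbit $\exp(\R w)\Gamma$ is then dense in $N_k\Gamma/\Gamma$. Translating by $b$ shows that $\exp(\R v)b\Gamma$ is dense in $N_kb\Gamma/\Gamma$.
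\end{proof}

The next lemma turns such density into regularity.

\begin{lem}\label{lem:polynomial}
Let $K\subset N^u$ be a connected $L$-invariant Lie subgroup, and let $(x,a)\mapsto\Theta_x(a)$ be a continuous vector-valued function on $M\times K$. Let $\mc T_x$ be the span of the right translates of the coordinates of $\Theta_x$. Suppose that $\mc T_{Lx}\circ L=\mc T_x$ for all $x$, and that $\dim\mc T_x\le q$ for a dense set of $x$. Then every $\Theta_x\circ\exp$ is a polynomial of degree less than $q$, with coefficients continuous in $x$.
\end{lem}

\begin{proof}
The condition $\dim\mc T_x\le q$ is expressed by the vanishing of determinants of values of $\Theta_x$. It is therefore closed, and holds for all $x$. Right translation gives a continuous representation $\tau$ of $K$ on $\mc T_x$. By Lie's theorem it is triangular over $\mathbb C$, with finitely many weights. If $L^nx=x$, the set of weights is invariant under the expanding map dual to $L^n$, so the only weight is zero. Then $d\tau(w)$ is nilpotent for each $w$, and for $u\in\mc T_x$ the function $u(\exp w)=(e^{d\tau(w)}u)(e)$ is a polynomial of degree less than $q$. Periodic points are dense, so the lemma follows from the continuity of $\Theta$.
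\end{proof}

\section{Linearizing the conjugacy}\label{sec:linearizing}

\subsection{Standing assumptions}\label{subsec:standing}

Let $f$ be a $C^{1+\theta}$ Anosov diffeomorphism and let $g$ be a homeomorphism with $g\circ L=f\circ g$. Then $D(x)=D_{g(x)}f\in GL(\mf n)$ is a cocycle over $L$. We assume that it has an invariant splitting
\[
\mf n=E^s(x)\oplus E_1(x)\oplus\dots\oplus E_\ell(x),\qquad \rank E_j=\dim\mf e_j,
\]
with $E^s$ the stable bundle, and that $g$, $D$, and the splitting are $\beta$-H\"older. We also assume that, in suitable $\beta$-H\"older norms,
\begin{equation}\label{eq:rates}
e^{\chi_j-\epsilon}|w|\le|D(x)w|\le e^{\chi_j+\epsilon}|w|\qquad(w\in E_j(x)),
\end{equation}
where $4\epsilon$ is less than $\chi_1$ and each gap $\chi_{j+1}-\chi_j$. We measure a vector at $x$ by the largest norm of its components. Constants may depend on $f$, but not on $x$ or on the number of iterates.

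Fix an index $i$. Write $E=E_i$, $A=D|_E$, $\chi=\chi_i$, and $E_{>i}=\bigoplus_{j>i}E_j$. Let $p(x)$ be the projection to $E(x)$ given by the splitting. Put $\kappa=0$ if $\rank E=1$, and $\kappa=2\epsilon$ otherwise, so that $\|A(x)\|\,\|A(x)^{-1}\|\le e^\kappa$. Our last assumption is
\begin{equation}\label{eq:bunching}
\kappa<\min\{\theta\chi_*/4,\ \gamma\chi_*\},
\end{equation}
where $\gamma\in(0,\beta]$ is the number given by Lemma \ref{lem:G}(d) below, which depends only on $L$, $\theta$, and $\beta$. In particular $A$ is fiber bunched.

For $a$ near $e$, define the small vector $\delta_x(a)\in\mf n$ by
\[
g(ax)=\exp(\delta_x(a))\,g(x).
\]
It tends to zero uniformly in $x$ as $a\to e$, and it vanishes only for $a=e$. Taylor's formula and the Baker--Campbell--Hausdorff formula give
\begin{align}
\delta_{Lx}(La)&=D(x)\delta_x(a)+O(|\delta_x(a)|^{1+\theta}),\label{eq:taylor}\\
\delta_x(ba)&=\delta_x(a)+\delta_{ax}(b)+O(|\delta_x(a)|\,|\delta_{ax}(b)|).\label{eq:bch}
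\end{align}
We will prove the following statement by induction on $i$.
\begin{itemize}
\item[$(P_i)$] For $a\in S_i$ near $e$, the components of $\delta_x(a)$ in $E^s$ and in $E_1,\dots,E_{i-1}$ are $O(|\delta_x(a)|^{1+\theta})$.
\end{itemize}
Property $(P_1)$ holds because $g$ carries local unstable manifolds of $L$ into those of $f$, which are uniformly $C^{1+\theta}$. \emph{In this section and the next we assume $(P_i)$.}

\subsection{The cocycle $G$}

\begin{lem}\label{lem:G}
For $a\in S_i$ the limit
\[
G_x(a)=\lim_{n\to\infty}A^n(L^{-n}x)\,p(L^{-n}x)\,\delta_{L^{-n}x}(L^{-n}a)\in E(x)
\]
exists, is continuous on $M\times S_i$, and has the following properties.
\begin{enumerate}
\item[(a)] $G_x(a)=p(x)\delta_x(a)+O(|\delta_x(a)|^{1+\theta})$ for $a$ near $e$.
\item[(b)] $G_{Lx}(La)=A(x)G_x(a)$.
\item[(c)] $G_x(ba)=G_x(a)+H_{ax,x}G_{ax}(b)$.
\item[(d)] $G_x(a)$ is $\gamma$-H\"older in $x$, uniformly for $a$ in a compact set, where $\gamma\in(0,\beta]$ depends only on $L$, $\theta$, and $\beta$.
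\end{enumerate}
\end{lem}

\begin{proof}
Replacing $(x,a)$ by a backward iterate, we may assume that $a$ is near $e$. Write $x_n=L^{-n}x$, $a_n=L^{-n}a$, and $\delta_n=\delta_{x_n}(a_n)$. Among the bundles $E_j$ with $j\ge i$, the inverse cocycle has the largest norm on $E$. So \eqref{eq:taylor} and $(P_i)$ give
\[
|\delta_{n+1}|\le\|A(x_{n+1})^{-1}\|\,|\delta_n|\,(1+C|\delta_n|^\theta).
\]
First this shows that $|\delta_n|\le e^{-n\chi_*/2}|\delta_0|$. The product of the last factors is then bounded, and so
\begin{equation}\label{eq:contraction}
|\delta_n|\le C|\delta_0|\prod_{j=1}^n\|A(x_j)^{-1}\|,\qquad \|A^n(x_n)\|\,|\delta_n|\le Ce^{n\kappa}|\delta_0|.
\end{equation}
Let $G^n_x(a)$ be the $n$th term of the defining sequence. By \eqref{eq:taylor} and $\kappa<\theta\chi_*/4$,
\begin{equation}\label{eq:cauchy}
|G^{n+1}_x(a)-G^n_x(a)|\le C\|A^n(x_n)\|\,|\delta_n|^{1+\theta}\le Ce^{-n\theta\chi_*/4}|\delta_0|^{1+\theta}.
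\end{equation}
This proves uniform convergence and (a). Part (b) is immediate from the definition.

The function $x\mapsto G_x^n(a)$ is $\beta$-H\"older with constant at most $C\Lambda^n$, where $\Lambda>1$ depends only on $L$. Hence
\[
|G_x(a)-G_y(a)|\le C\Lambda^nd(x,y)^\beta+Ce^{-n\theta\chi_*/4}
\]
for every $n$. Choosing $n$ to balance the two terms proves (d).

For (c), put $y=ax$, $y_n=L^{-n}y$, and $\delta_n'=\delta_{y_n}(L^{-n}b)$. By \eqref{eq:bch} we have $|\delta_n'|\le C|\delta_n|+C|\delta_{x_n}(L^{-n}(ba))|$. So \eqref{eq:contraction} gives $\|A^n(x_n)\|\,|\delta_n'|\le Ce^{n\kappa}$. Now write \eqref{eq:bch} at time $-n$ and apply $A^n(x_n)p(x_n)$. The error term is $O(e^{n\kappa}|\delta_n|)$. Replacing $p(x_n)\delta_n'$ by $p(x_n)p(y_n)\delta_n'$ costs $O(e^{n\kappa}d(x_n,y_n)^\beta)$. Both tend to zero, so
\[
G^n_x(ba)=G^n_x(a)+A^n(x_n)\,p(x_n)\,A^n(y_n)^{-1}G_y^n(b)+o(1).
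\]
The operator applied to $G^n_y(b)$ converges to $H_{y,x}$.
\end{proof}

\section{Parallel directions}\label{sec:parallel}

\begin{defn}
An element $a\in S_i$ is \emph{parallel} if $G_{bx}(a)=H_{x,bx}G_x(a)$ for all $x\in M$ and $b\in N^u$. A subspace $V\subset\mf e_i$ is parallel if every element of $\exp V$ is.
\end{defn}

By Lemma \ref{lem:G}, the parallel elements form a closed $L$-invariant subgroup, on which each $G_x$ is a homomorphism. In this section we find a nonzero $L$-invariant parallel subspace under the hypotheses of each rigidity theorem.

\subsection{Isometric quotients}

\begin{lem}\label{lem:isometric}
Let $F'\subset F\subset E$ be $\beta$-H\"older invariant subbundles, and suppose that $e^{-\chi}A$ preserves a continuous inner product on $F/F'$. Let $V\subset\mf e_i$ be an $L$-invariant subspace with $G_x(\exp v)\in F(x)$ for all $x\in M$ and $v\in V$. Let $\sigma(v)$ be the section $x\mapsto G_x(\exp v)+F'(x)$ of $F/F'$. Then:
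\begin{enumerate}
\item each $\sigma(v)$ is invariant under unstable holonomy;
\item $\sigma$ is linear, and its kernel is an $L$-invariant subspace of codimension at most $\rank F/F'$ in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
The holonomies act isometrically on $F/F'$, since $H_{x,y}$ is obtained by conjugating $H_{L^{-n}x,L^{-n}y}$ by isometries, and the latter is asymptotically an isometry. On the $L^2(m)$ sections of $F/F'$ we therefore have unitary operators
\[
(\pi(a)\xi)(x)=H_{ax,x}\,\xi(ax)\quad(a\in N^u),\qquad (U\xi)(Lx)=e^{-\chi}A(x)\xi(x).
\]
The family $\pi$ is strongly continuous, and $U\pi(a)=\pi(La)U$. Lemma \ref{lem:G} gives
\[
\sigma(Lv)=e^\chi U\sigma(v),\qquad \sigma((s+t)v)=\sigma(sv)+\pi(\exp sv)\sigma(tv).
\]
By the first identity, $\|\sigma(v)\|\le C|v|$ for $|v|\le1$. By the second, $t\mapsto\sigma(tv)$ is then a Lipschitz curve in a Hilbert space. It is therefore differentiable at some point, and by the second identity again it is differentiable at $0$. Call the derivative $\xi$.

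Let $R=e^{-\chi}L$, an orthogonal map of $V$. Then
\[
U^{-n}\sigma(R^nv)=e^{n\chi}\sigma(e^{-n\chi}v)\longrightarrow\xi .
\]
Choose $n_j\to\infty$ with $R^{n_j}\to\Id$. As $U$ is unitary and $\sigma$ is continuous, $U^{n_j}\xi\to\sigma(v)$. For $a\in N^u$ it follows that
\[
\|\pi(a)\sigma(v)-\sigma(v)\|=\lim_j\|\pi(L^{-n_j}a)\xi-\xi\|=0.
\]
Since $\sigma(v)$ is a continuous section, this proves the first claim.

Consider the $a\in S_i$ for which $x\mapsto G_x(a)$ takes values in $F$ and is holonomy invariant modulo $F'$. By Lemma \ref{lem:G}(c) they form a closed subgroup, on which $G_x$ modulo $F'$ is a continuous homomorphism to a vector space. The Lie algebra of this subgroup contains $V$, so $\sigma$ is linear. Finally, the pointwise norm of $\sigma(v)$ is continuous and $N^u$-invariant, hence constant. Thus $\sigma(v)=0$ as soon as it vanishes at one point, which bounds the codimension of the kernel. The kernel is invariant because $\sigma(Lv)=e^\chi U\sigma(v)$.
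\end{proof}

\subsection{Periodic exponents}

\begin{prop}\label{prop:periodic}
If all exponents of $A$ at periodic points equal $\chi$, then $\mf e_i$ contains a nonzero $L$-invariant parallel subspace.
\end{prop}

\begin{proof}
Take the flag of Theorem \ref{thm:KS}(2), and put $V_q=\mf e_i$. Suppose that $V_j$ is $L$-invariant, that $\dim V_j\ge\rank F_j$, and that $G_x(\exp V_j)\subset F_j(x)$ for all $x$. Apply Lemma \ref{lem:isometric} to $F_{j-1}\subset F_j$ and $V_j$, and let $V_{j-1}$ be the kernel. It has the same three properties with $j-1$ in place of $j$. In particular $V_1\neq0$. The lemma applied to $0\subset F_1$ shows that $V_1$ is parallel.
\end{proof}

\subsection{The measure of maximal entropy}

Put $\Psi_x(v)=G_x(\exp v)$ for $v\in\mf e_i$.

\begin{lem}\label{lem:nonzero}
There is a $C^1$ neighborhood of $L$, depending only on $L$, such that if $f$ lies in it and $g$ is the conjugacy near the identity, then $\Psi_x(v)\ne0$ for all $x$ and all $v\neq0$.
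\end{lem}

\begin{proof}
In this proof we use the fixed inner product on $\mf n$. Let $\mc C$ be the cone of vectors whose $\mf s_{i+1}$-component is at least as long as the complementary component. The map $L$ sends $\mc C$ strictly into itself. Fix $\rho>0$ much smaller than the size of the charts $w\mapsto\exp(w)y$. If $f$ is $C^1$ close to $L$, then $g$ is $C^0$ close to the identity, and the following hold for all $y\in M$.
\begin{enumerate}
\item[(i)] If $w\in\mc C$ and $|w|\le2\rho$, then $f(\exp(w)y)=\exp(w')f(y)$ for a small $w'\in\mc C$.
\item[(ii)] The nonzero vectors of $E_{>i}(y)$ lie in the interior of $\mc C$.
\item[(iii)] If $w\in\mf e_i$ and $|w|\le\rho$, then $|\delta_y(\exp w)|\le2\rho$. If also $|w|\ge e^{-\chi}\rho$, then $\delta_y(\exp w)\notin\mc C$.
\end{enumerate}
Suppose that $\Psi_x(v)=0$ with $v\ne0$. After iterating, we may assume that $e^{-\chi}\rho\le|v|\le\rho$. Put $\delta_n=\delta_{L^{-n}x}(\exp L^{-n}v)$. By $(P_i)$ and Lemma \ref{lem:G}(a,b), the vector $\delta_n$ is within $O(|\delta_n|^{1+\theta})$ of $E_{>i}(L^{-n}x)$. By (ii), $\delta_n\in\mc C$ for large $n$. Applying (i) $n$ times gives $\delta_0\in\mc C$, which contradicts (iii).
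\end{proof}

\begin{prop}\label{prop:mme}
Let $f$ and $g$ be as in Lemma \ref{lem:nonzero}. Suppose that $\mf e_i$ is abelian and that all exponents of $A$ with respect to $m$ equal $\chi$. Then $\mf e_i$ contains a nonzero $L$-invariant parallel subspace.
\end{prop}

\begin{proof}
\emph{Step 1: $\Psi_x$ is a homeomorphism.} Since $\mf e_i$ is abelian, Lemma \ref{lem:G}(c) reads
\begin{equation}\label{eq:additive}
\Psi_x(w+v)=\Psi_x(w)+H_{y,x}\Psi_y(v),\qquad y=\exp(w)x.
\end{equation}
So $\Psi_x$ is injective by Lemma \ref{lem:nonzero}. By compactness there is $c>0$ with $|\Psi_x(v)|\ge c$ for all $x$ and $1\le|v|\le e^\chi$. By equivariance the same bound holds for all $|v|\ge1$, and $\Psi_x$ is proper. By invariance of domain, $\Psi_x\colon\mf e_i\to E(x)$ is a homeomorphism.

If $\rank E=1$, put $F=E$ and $V=\mf e_i$, and go to Step 4. In Steps 2 and 3 we thus have $\kappa=2\epsilon$.

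\emph{Step 2: stable translations are differentiable.} Fix $s\in N^s$. For small $v\ne0$, choose $n$ with $1\le|L^nv|<e^\chi$. By equivariance,
\[
\Psi_{sy}(v)-H^s_{y,sy}\Psi_y(v)=A^n(sy)^{-1}\left[\Psi_{L^n(sy)}(L^nv)-H^s_{L^ny,L^n(sy)}\Psi_{L^ny}(L^nv)\right].
\]
The bracket is $O(e^{-n\gamma\chi_*})$ by Lemma \ref{lem:G}(d). Also $\|A^n(sy)^{-1}\|\le e^{-n(\chi-\epsilon)}$ and $|\Psi_y(v)|\ge ce^{-n(\chi+\epsilon)}$. Since $2\epsilon<\gamma\chi_*$, we obtain
\[
\Psi_{sy}(v)=H^s_{y,sy}\Psi_y(v)+o(|\Psi_y(v)|)\qquad(v\to0).
\]
Combine this with \eqref{eq:additive} at $x$ and at $sx$, and recall that $s$ commutes with $\exp w$. We find that $\Psi_{sx}\circ\Psi_x^{-1}$ is differentiable at each point $\Psi_x(w)$, with derivative
\begin{equation}\label{eq:derivative}
H_{sy,sx}\,H^s_{y,sy}\,H_{x,y},\qquad y=\exp(w)x.
\end{equation}

\emph{Step 3: a conformal subbundle comes from a subspace.} Theorem \ref{thm:KS}(1) gives a conformal subbundle $F$ for an iterate on a finite cover. Passing to a component and a further iterate, we may assume that the cover is $N/\Gamma'$ and that the base map is a power of $L$. The cocycle $G$, the holonomies, and the conclusions of Steps 1 and 2 all lift, and Lemma \ref{lem:isometric} applies on the cover. An element that is parallel on the cover is parallel on $M$. Moreover, the parallel elements form an $L$-invariant group and $\mf e_i$ is abelian, so the span of the $L$-iterates of a parallel subspace is parallel. We may therefore work on the cover with the iterate, and we keep the same notation.

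The linear maps \eqref{eq:derivative} carry $F(x)$ to $F(sx)$. As $\Psi_{sx}\circ\Psi_x^{-1}$ fixes the origin, it too maps $F(x)$ into $F(sx)$. So for each $v$ the closed set $\{x:\Psi_x(v)\in F(x)\}$ is $N^s$-invariant, and by minimality it is empty or everything. Hence
\[
V=\Psi_x^{-1}(F(x))
\]
does not depend on $x$. It is closed and $L$-invariant, it is a subgroup by \eqref{eq:additive}, and it is homeomorphic to $F(x)$. It is therefore a linear subspace of dimension $\rank F$.

\emph{Step 4: the conformal factor is cohomologous to a constant.} Let $d=\dim V$, let $B$ be the unit ball of $V$, and give the fibers of $F$ the volume induced from the fixed inner product on $\mf n$. Let $J^n(x)$ be the Jacobian of $A^n(x)$ on $F(x)$. Define a measure on $V$ by $\nu_x(Y)=\operatorname{vol}\Psi_x(Y)$. By Step 1, $C^{-1}\le\nu_x(B)\le\nu_x(2B)\le C$ for all $x$. By \eqref{eq:additive} and equivariance,
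\[
\nu_x(w+L^{-n}B)\ge C^{-1}J^n(\exp(w)x)^{-1}\qquad(w\in B,\ n\ge0).
\]
On the other hand, Fubini's theorem gives
\[
\int_B\nu_x(w+L^{-n}B)\,dw\le\nu_x(2B)\operatorname{vol}(L^{-n}B)\le Ce^{-nd\chi}.
\]
Put $\psi=\log J^1-d\chi$ and $\psi_n=\sum_{j=0}^{n-1}\psi\circ L^j$. Integrating over $x$, and using the invariance of $m$ under translations, we get
\[
\int e^{-\psi_n}\,dm\le C.
\]
The hypothesis on the exponents says that $\int\psi\,dm=0$. Since $|t|\le e^{-t}+t$ for real $t$, the sums $\psi_n$ are bounded in $L^1(m)$. For a H\"older function of mean zero, either $\psi_n/\sqrt n$ converges in law to a nondegenerate Gaussian, or $\psi$ is a H\"older coboundary \cite[Ch.~4]{PP}. So $\psi$ is a coboundary. The conformal class on $F$ therefore contains a continuous inner product preserved by $e^{-\chi}A$. Lemma \ref{lem:isometric}, with $F'=0$, shows that $V$ is parallel.
\end{proof}

\section{Proof of the rigidity theorems}\label{sec:proof}

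The following proposition is the inductive step. It does not require $\mf e_i$ to be abelian.

\begin{prop}\label{prop:step}
Under the assumptions of Subsection \ref{subsec:standing}, suppose that $(P_i)$ holds and that $\mf e_i$ contains a nonzero $L$-invariant parallel subspace $V$. Then $(P_{i+1})$ holds. Moreover, there is a H\"older family of isomorphisms $X(x)\colon\mf e_i\to E(x)$ such that
\[
\delta_x(\exp w)=X(x)w+o(|w|)\qquad(w\in\mf e_i,\ w\to0).
\]
\end{prop}

\begin{proof}
\emph{Step 1: $G$ is linear.} We show, for $j=\ell,\ell-1,\dots,i$ in turn, that $G_x(\exp w)$ is a linear function of $w_i$ when $w\in\mf s_j$. For $j>i$ this means that $G$ vanishes on $S_j$. So we may assume that $G$ vanishes on $S_{j+1}$.

Let $a\in\exp V$ and $b\in S_j$. Then $ba\in S_{j+1}ab$, so $G_x(ba)=G_x(ab)$ by Lemma \ref{lem:G}(c). Expanding both sides, and using that $a$ is parallel, we get
\[
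G_x(a)+H_{ax,x}G_{ax}(b)=G_x(b)+G_x(a).
\]
Hence $G_{ax}=H_{x,ax}G_x$ on $S_j$. Let $\mc F_x$ be the space of functions on $S_j$ spanned by the constants and the coordinates of $G_x$. It has dimension at most $1+\rank E$, and we have shown that $\mc F_{ax}=\mc F_x$ for $a\in\exp V$.

Let $x$ belong to the dense set of Lemma \ref{lem:density}, and let $b\in S_j$. By sortedness $S_j\subset N_k$, where $k$ is the layer of $\chi_i$. So $bx$ is a limit of points $ax$ with $a\in\exp V$. A finite-dimensional space of functions is closed under pointwise limits, so $\mc F_{bx}\subset\mc F_x$. By Lemma \ref{lem:G}(c), the right translates by $b$ of the coordinates of $G_x$ lie in $\mc F_{bx}$, and hence in $\mc F_x$. Lemma \ref{lem:polynomial} now shows that for every $x$ the function $G_x\circ\exp$ is a polynomial on $\mf s_j$, with bounded degree and bounded coefficients.

Let $c_x$ be the part of this polynomial that has degree $\alpha_t$ in $\mf e_t$ for each $t\ge j$. By equivariance,
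\[
c_x(w)=A^n(L^{-n}x)\,c_{L^{-n}x}(L^{-n}w)=O\big(e^{n(\chi+\epsilon-\sum_t\alpha_t\chi_t)}\big).
\]
So $c_x=0$ unless $\sum_t\alpha_t\chi_t\le\chi+\epsilon$. There is no constant term, and so only the term linear in $w_i$ survives. This completes the induction. We have shown that
\[
G_x(\exp w)=X(x)w_i\quad(w\in\mf s_i),\qquad A(x)X(x)=X(Lx)L,
\]
with $X(x)$ linear. The family $X$ is H\"older by Lemma \ref{lem:G}(d). Since $G$ vanishes on $S_{i+1}$, Lemma \ref{lem:G}(a) and $(P_i)$ give $(P_{i+1})$.

\emph{Step 2: $X(x)$ is invertible.} Suppose that $X(x)v=0$ with $v\ne0$. Then $G_x$ vanishes on the subgroup $K=\exp(\R v\oplus\mf s_{i+1})$. By Lemma \ref{lem:G}(c), $G_{ax}(b)=0$ for all $a,b\in K$. For $a,b\in K$ near $e$, the vector $\delta_{ax}(b)$ is therefore within $O(|\delta_{ax}(b)|^{1+\theta})$ of $E_{>i}(ax)$. By \eqref{eq:bch}, the difference $\delta_x(ba)-\delta_x(a)$ has a nonzero $E_{>i}(x)$-component if $b\ne e$. So the $E_{>i}(x)$-component of $\delta_x$ is a continuous injection on a neighborhood of $e$ in $K$. This is impossible, because $\dim K=1+\rank E_{>i}$.

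\emph{Step 3: differentiability.} Renorm $E$ so that each $X(x)$ is an isometry. Then $\|A(x)^{-1}\|=e^{-\chi}$, and the proof of \eqref{eq:contraction} applies in the new norm. Applying \eqref{eq:contraction} to an iterate $L^nw$ of fixed small size gives $|\delta_x(\exp w)|\le C|w|$ for small $w\in\mf e_i$.

If $i<\ell$, let $u_x(w)$ be the $E_{>i}$-component of $\delta_x(\exp w)$. By \eqref{eq:taylor},
\[
|u_x(w)|\le e^{-\chi_{i+1}+\epsilon}|u_{Lx}(Lw)|+C|w|^{1+\theta}.
\]
The finite number $\omega=\limsup_{w\to0}\sup_x|u_x(w)|/|w|$ thus satisfies $\omega\le e^{\chi-\chi_{i+1}+\epsilon}\omega$, so $\omega=0$. The remaining components of $\delta_x(\exp w)$ are given by $(P_i)$ and Lemma \ref{lem:G}(a).
\end{proof}

\begin{thm}\label{thm:sufficiency}
Let $L$ be irreducible with sorted spectrum. Let $f$ be a $C^{1+\theta}$ Anosov diffeomorphism that is topologically conjugate to $L$. The conjugacy is $C^{1+}$ in each of the following cases.
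\begin{enumerate}
\item $f$ has the periodic exponents of $L$.
\item The Lyapunov subspaces of $L$ are abelian, $f$ is sufficiently $C^1$ close to $L$, and the exponents of $f$ for its measure of maximal entropy are those of $L$.
\end{enumerate}
The closeness required in the second case depends only on $L$ and $\theta$, and only on $L$ if the spectrum is simple.
\end{thm}

\begin{proof}
We first check the assumptions of Subsection \ref{subsec:standing}. A conjugacy between Anosov diffeomorphisms is H\"older. In the first case, Theorem \ref{thm:DG} gives the splitting. It determines $\beta$, after which $\epsilon$ may be taken as small as we like.

In the second case, let $g$ be the conjugacy near the identity. The splitting is the continuation of the dominated splitting of $L$. On a fixed $C^1$ neighborhood of $L$ the H\"older exponent $\beta$ can be chosen depending only on $L$ and $\theta$, and $\epsilon$ tends to zero as $f$ approaches $L$. If the spectrum is simple, then $\kappa=0$ and \eqref{eq:bunching} imposes no condition. The measure of maximal entropy of $f$ is $g_*m$.

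By \eqref{eq:rates}, the relevant exponents of $D|_{E_i}$ lie within $\epsilon$ of $\chi_i$, so they equal $\chi_i$. Starting from $(P_1)$, we now apply, for $i=1,\dots,\ell$, Proposition \ref{prop:periodic} or Proposition \ref{prop:mme}, followed by Proposition \ref{prop:step}. We conclude that $g$ has a H\"older derivative in the direction of each $w\in\mf e_i$, and that these derivatives map $\mf e_i$ isomorphically onto $E_i$. The same argument for $f^{-1}$ treats the stable directions. Thus $g$ has H\"older derivatives along a smooth frame, and they are linearly independent at each point. So $g$ is a $C^{1+}$ diffeomorphism.
\end{proof}

This proves that (1) implies (2) in Theorem \ref{thm:periodic}. It also proves sufficiency in Theorem \ref{thm:main}. Indeed, if $f$ preserves a volume with the exponents of $L$, then by Pesin's formula that volume has entropy $h_{\mathrm{top}}(L)=h_{\mathrm{top}}(f)$. It is therefore the unique measure of maximal entropy.

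\section{Higher regularity}

We prove the first assertion of Theorem \ref{thm:regularity}. Let $f$ be $C^\infty$, and let $g$ be a $C^1$ diffeomorphism with $g\circ L=f\circ g$.

Give the coordinates on $\mf e_j$ the weight $\chi_j$. Call a polynomial map of $\mf n^u$ \emph{subresonant} if, for each $i$, its $\mf e_i$-component has weighted degree at most $\chi_i$. Constant terms are allowed. Such a component is a linear function of $\xi_i$ plus a polynomial in $\xi_1,\dots,\xi_{i-1}$. The invertible subresonant maps form a group.

Since $Dg$ conjugates $Df$ to $L$, the normal form theorem applies to the unstable foliation of $f$; see \cite{GK,KS16} and \cite[Thm.~4.6]{Kal20}. It gives $C^\infty$ diffeomorphisms $\Phi_x\colon W^u_f(g(x))\to\mf n^u$, depending continuously on $x$ in the $C^\infty$ topology, with these properties:
\begin{itemize}
\item $\Phi_x(g(x))=0$, and the derivative of $\Phi_x$ at $g(x)$ is $(D_xg)^{-1}$;
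\item $P_x=\Phi_{Lx}\circ f\circ\Phi_x^{-1}$ is subresonant;
\item $Q_{x,b}=\Phi_x\circ\Phi_{bx}^{-1}$ is subresonant for each $b\in N^u$.
\end{itemize}
Put $\Theta_x(a)=\Phi_x(g(ax))$ for $a\in N^u$, and let $\Theta_{x,i}$ be its $\mf e_i$-component. Then $\Theta_x(\exp w)=w+o(|w|)$ uniformly in $x$, and
\begin{equation}\label{eq:normal}
\Theta_{Lx}(La)=P_x(\Theta_x(a)),\qquad \Theta_x(ab)=Q_{x,b}(\Theta_{bx}(a)).
\end{equation}
Note that $P_x(0)=0$ and $D_0P_x=L$.

\begin{lem}\label{lem:layer}
If $\chi_i$ occurs in the $k$th layer, then $\Theta_{x,i}\circ\exp$ is a polynomial on $\mf n^u\cap\mf n_k$, with degree and coefficients bounded uniformly in $x$.
\end{lem}

\begin{proof}
We first claim that $\Theta_{x,j}(a)=(\log a)_j$ for $a\in S_i$ and $j\le i$. Suppose that the components of index less than $j$ vanish on $S_i$ for all $x$. Then \eqref{eq:normal} gives
\[
\Theta_{x,j}(a)=L^n\Theta_{L^{-n}x,j}(L^{-n}a)=(\log a)_j+o(e^{n(\chi_j-\chi_i)}).
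\]
The claim follows by induction on $j$.

Let $C_{x,b}$ be the coefficient of $\xi_i$ in the $\mf e_i$-component of $Q_{x,b}$. From $Q_{Lx,Lb}\circ P_{bx}=P_x\circ Q_{x,b}$ we get $C_{x,b}=L^nC_{L^{-n}x,L^{-n}b}L^{-n}$. The map $L$ is a similarity of $\mf e_i$, and $C_{L^{-n}x,L^{-n}b}\to\Id$. So $C_{x,b}=\Id$. By \eqref{eq:normal} and the claim,
\[
\Theta_{x,j}(ab)=\Theta_{x,j}(b)+(\log a)_j\qquad(a\in S_i,\ b\in N^u,\ j\le i).
\]
Since $bab^{-1}\in aS_{i+1}$, the same formula holds for $\Theta_{x,j}(ba)$.

Let $\mc F_x$ be the finite-dimensional space of functions on $N^u$ obtained by composing $\Theta_x$ with real polynomials of weighted degree at most $\chi_i$. By \eqref{eq:normal}, $\mc F_{Lx}\circ L=\mc F_x$, and right translation by $b$ carries $\mc F_x$ onto $\mc F_{bx}$. The last paragraph shows that right translation by $a\in S_i$ preserves $\mc F_x$, so $\mc F_{ax}=\mc F_x$. By Lemma \ref{lem:density} with $V=\mf e_i$, for a dense set of $x$ we have $\mc F_{bx}\subset\mc F_x$ for all $b\in N^u\cap N_k$. Now apply Lemma \ref{lem:polynomial}, with $K=N^u\cap N_k$, to the list of all monomials in $\Theta_x$ of weighted degree at most $\chi_i$.
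\end{proof}

Fix a non-integer $r$ with $1<r<r(L)$, and fix an index $j$. We claim that for each $i$,
\begin{equation}\label{eq:expansion}
\Theta_{x,i}(\exp v)=T_{x,i}(v)+O(|v|^r)\qquad(v\in\mf e_j,\ |v|\le1),
\end{equation}
where $T_{x,i}$ is a polynomial of degree less than $r$ with bounded coefficients. We use induction on $i$. If the layer of $\chi_i$ is no deeper than that of $\chi_j$, this follows from Lemma \ref{lem:layer}. Otherwise $\chi_i>r\chi_j$. By \eqref{eq:normal} and the inductive hypothesis,
\[
\Theta_{Lx,i}(\exp Lv)=L\,\Theta_{x,i}(\exp v)+q_x(v)+O(|v|^r),
\]
where $q_x$ is a polynomial of degree less than $r$ with bounded coefficients. The series
\[
T_{x,i}(v)=-\sum_{n\ge0}L^{-n-1}q_{L^nx}(L^nv)
\]
converges because $\chi_i>r\chi_j$, and $T_{Lx,i}(Lv)=LT_{x,i}(v)+q_x(v)$. The remainder $\varrho_x(v)=\Theta_{x,i}(\exp v)-T_{x,i}(v)$ therefore satisfies
\[
|\varrho_x(v)|\le e^{-\chi_i}|\varrho_{Lx}(Lv)|+C|v|^r.
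\]
Iterating until $|L^nv|\ge1$, and using $\chi_i>r\chi_j$ again, gives \eqref{eq:expansion}.

Now compose with $\Phi_x^{-1}$. For $v\in\mf e_j$, the curve $t\mapsto g(\exp(tv)x)$ agrees in smooth charts with a polynomial of bounded size up to $O(|t|^r)$, uniformly in $x$. As $x$ is arbitrary, the same is true around every value of $t$. By the converse of Taylor's theorem \cite{Cam}, these curves are uniformly $C^r$. The same argument applies to the stable Lyapunov subspaces.

Finally, choose a basis of $\mf n$ consisting of vectors in Lyapunov subspaces, listed from the deepest layer upward. Each initial segment spans an ideal. Journ\'e's lemma \cite{Jou} says that, for non-integer $r$, a function that is uniformly $C^r$ along two transverse foliations with uniformly smooth leaves is $C^r$. Applying it successively inside the orbits of the corresponding subgroups shows that $g$ is $C^r$. So is $g^{-1}$, by the inverse function theorem. \qed

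\section{Necessity of the conditions and sharpness}\label{sec:necessity}

In this section $L$ is an arbitrary Anosov automorphism. A single construction gives all of the remaining assertions.

\begin{prop}\label{prop:shear}
Let $\mf a$ be a rational $L$-invariant subspace with $\mf n_{k+1}\subset\mf a\subset\mf n_k$. Suppose that $L$ has an eigenvalue $\lambda$ on $\mf a/\mf n_{k+1}$ and an eigenvalue $\mu$ on $\mf n/\mf a$, both on the same side of the unit circle. Put $r_0=\log|\lambda|/\log|\mu|$. Then there are volume-preserving diffeomorphisms $f$, arbitrarily $C^\infty$ close to $L$, such that:
\begin{enumerate}
\item $f$ has the exponents of $L$ for every invariant measure;
\item no conjugacy from $f$ to $L$ is $C^r$ for any $r>r_0$, and none is $C^1$ if $r_0=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Passing to inverses if necessary, assume that $|\lambda|,|\mu|>1$. The subspace $\mf a$ is an ideal. Let $\bar M=N/\exp(\mf a)\Gamma$, with projection $x\mapsto\bar x$ and induced automorphism $\bar L$. Choose a complex linear form $\eta$ on $\mf a/\mf n_{k+1}$ with $\eta\circ L=\lambda\eta$, and a vector $w\in\mf a$ with $\eta(w)=1$. For a small real function $\varphi\in C^\infty(\bar M)$, put
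\[
f(x)=\exp(\varphi(\bar x)w)\,L(x).
\]
Its differential is $v\mapsto\Ad_{\exp(\varphi w)}Lv+d\varphi(\bar v)w$. This map preserves the flag $\mf n\supset\mf a\supset\mf n_{k+1}\supset\mf n_{k+2}\supset\cdots$ and acts as $L$ on each successive quotient. So $f$ preserves $m$ and satisfies the first claim.

On $M'=N/N_{k+1}\Gamma$ the subgroup $\exp(\mf a/\mf n_{k+1})$ is central. The map $h'(x)=\exp(\psi(\bar x))x$ conjugates the map induced by $f$ to the map induced by $L$, provided that $\psi\colon\bar M\to\mf a/\mf n_{k+1}$ solves
\[
\psi\circ\bar L+\varphi w=L\psi .
\]
By hyperbolicity this equation has a unique continuous solution, which is small with $\varphi$. Let $h$ be the conjugacy near the identity with $h\circ f=L\circ h$. Projecting $h$ to $M'$, and composing $h'$ with the projection, gives two nearby semiconjugacies from $f$ to an expansive map. They must coincide. So $\psi$ is at least as regular as $h$, and hence so is
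\[
u=\eta\circ\psi=\sum_{n\ge0}\lambda^{-n-1}\varphi\circ\bar L^n .
\]

Let $O$ be a small closed neighborhood of the identity coset $o\in\bar M$, and consider only functions $\varphi$ supported in the complement of $O$. Let $W\subset\mf n/\mf a$ be an invariant line or plane on which $L$ is a similarity of ratio $|\mu|$. Let $W_0$ be a ball in $W$ centered at $0$ with $\exp(W_0)o\subset O$. The function $\hat u(v)=u(\exp(v)o)$ satisfies
\[
\hat u(v)=\lambda^n\hat u(L^{-n}v)\qquad(v\in W_0,\ n\ge0).
\]
Suppose that $h$ is $C^r$ with $r_0<r<r_0+1$, or that $h$ is $C^1$ and $r_0=1$. Replace $\hat u$ on the right by its Taylor polynomial at $0$. The error tends to zero as $n\to\infty$. So on $W_0$ the function $\hat u$ is a limit of polynomials of degree at most $r_0+1$, and is itself such a polynomial.

It remains to find $\varphi$ for which this fails. Take any number of nonzero vectors $v_j\in W_0$ lying on distinct $L$-orbits. The points $\exp(v_j)o$ have disjoint orbits, and each forward orbit leaves $O$ by expansivity. The functionals $\varphi\mapsto\hat u(v_j)$ are thus given by mutually singular atomic measures, each nonzero outside $O$. They are linearly independent, so the functions $\hat u$ span an infinite-dimensional space as $\varphi$ varies. Hence for some $\varphi$ the function $\hat u$ is not a polynomial of degree at most $r_0+1$. The same holds for all small nonzero multiples of $\varphi$.
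\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:main}, \ref{thm:periodic}, and \ref{thm:regularity}]
If $M$ is not a torus, choose eigenvalues $\lambda,\mu$ attaining the minimum $r(L)$. Let $k$ be the layer of $\lambda$, and take $\mf a=\mf n_k$. Proposition \ref{prop:shear} applies with $r_0=r(L)$. This proves the second assertion of Theorem \ref{thm:regularity}. If the spectrum is not sorted, it gives perturbations that are not $C^1$ conjugate to $L$.

Now suppose that the characteristic polynomial on the $k$th layer is reducible. Among the eigenvalues on this layer that lie outside the unit circle, let $\lambda$ have the least modulus. The layer contains a rational invariant subspace $\mf a/\mf n_{k+1}$ whose characteristic polynomial is the minimal polynomial of $\lambda$, and this subspace is proper. On $\mf n_k/\mf a$ the map $L$ is hyperbolic with determinant $\pm1$, so it has an eigenvalue $\mu$ with $|\mu|>1$. Then $|\mu|\ge|\lambda|$, and Proposition \ref{prop:shear} applies with $r_0\le1$.

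This proves necessity in Theorem \ref{thm:main}, and shows that (3) implies (1) in Theorem \ref{thm:periodic}. That (2) implies (3) is structural stability.
\end{proof}

\section{Examples}

\begin{example}[Large multiplicities]
Let $L$ be irreducible with sorted simple spectrum. For instance, take a hyperbolic automorphism of $\mathbb T^2$, or the two-step example in \cite{DeW}. For a prime $q$, define an automorphism of $M^q$ by
\[
L_q(x_1,\dots,x_q)=(Lx_q,x_1,\dots,x_{q-1}).
\]
Its Lyapunov subspaces are abelian of dimension $q$, and $r(L_q)=r(L)$. If $P(t)$ is the characteristic polynomial of $L$ on a layer, then that of $L_q$ is $P(t^q)$. This is irreducible unless a root $\lambda$ of $P$ is a $q$th power in $\Q(\lambda)$. As $\lambda$ is a unit of infinite order, that happens for only finitely many $q$. So $L_q$ is locally Lyapunov spectrum rigid for all large primes $q$. Its iterate $L_q^q=L\times\dots\times L$ is reducible, and so is not rigid.
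\end{example}

\begin{example}[A non-abelian Lyapunov subspace]
Give $\R^3$ the Heisenberg product
\[
(x,y,z)(x',y',z')=(x+x',\ y+y',\ z+z'+xy'-x'y).
\]
Let $N$ be the product of two copies of this group, and embed $\Gamma=\Z[\sqrt3]^3$ in $N$ by the two real embeddings of $\Z[\sqrt3]$. With $u=2+\sqrt3$, the map $(x,y,z)\mapsto(uy,x,-uz)$ of $\Gamma$ extends to an Anosov automorphism $L$. The characteristic polynomials on the layers are $t^4-4t^2+1$ and $t^2+4t+1$. So $L$ is irreducible, and $r(L)=2$.

The weak unstable subspace is a contact plane in $\mf n^u$, so there is no weak unstable foliation. Nevertheless, by Theorems \ref{thm:periodic} and \ref{thm:regularity}, every $C^\infty$ Anosov diffeomorphism that is topologically conjugate to $L$ and has its periodic exponents is $C^r$ conjugate to $L$ for all $r<2$. The exponent $2$ cannot be increased. We do not know whether this $L$ is locally Lyapunov spectrum rigid.
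\end{example}

\end{document}
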